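\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\grt}{\mathfrak{grt}_1}
\newcommand{\lgrt}{\mathfrak{lgrt}}
\newcommand{\sym}{\mathbf{s}}
\newcommand{\W}{\mathcal{W}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\title{Double shuffle relations and double pentagons}
\author{Claude}
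\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the depth-graded form of Drinfeld's pentagon equation. We first prove that it is self-dual: the change of variables which exchanges the shuffle and the harmonic relations carries its solutions to the solutions of a second, harmonic, pentagon equation. We then solve it completely in characteristic $2$. The solutions form a Lie algebra generated by the elements $\ad_x^k(y)$, with explicit quadratic relations. This Lie algebra is Koszul, its homology is given by the Steinberg modules of the groups $\GL_d(\F_2)$, and its enveloping algebra has a basis indexed by the admissible monomials of the Lambda algebra. This is a mod $2$ counterpart of the Broadhurst--Kreimer conjecture, valid in all weights and depths. As a consequence, we obtain upper bounds for depth-graded multiple zeta values.
\end{abstract}
\maketitle

\section{Introduction}

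\subsection{Multiple zeta values and the linearized double shuffle Lie algebra}
The multiple zeta value $\zeta(k_1,\ldots,k_d)$ has weight $k_1+\cdots+k_d$ and depth $d$. The regularized double shuffle relations among these numbers \cite{IKZ} are encoded by Racinet's Lie algebra $\mathfrak{dmr}_0$ \cite{Racinet}. They take a simple form modulo lower depth.

Let $\K$ be a field and let $\mathbb{L}(x,y)$ be the free Lie algebra over $\K$. The \emph{weight} is the total degree and the \emph{depth} is the degree in $y$. The elements $e_k=\ad_x^k(y)$, $k\ge 0$, generate a free associative algebra $C$, and the Lie polynomials of positive depth are exactly the Lie polynomials in the $e_k$. We record an element of the depth $d$ part $C_d$ by a commutative polynomial,
\[
\psi=\sum c_{k_1\ldots k_d}\,e_{k_1}\cdots e_{k_d}\quad\longleftrightarrow\quad P_\psi=\sum c_{k_1\ldots k_d}\,u_1^{k_1}\cdots u_d^{k_d}.
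\]
A polynomial is \emph{alternal} if its sum over the $(p,d-p)$-shuffles of the variables vanishes for all $0<p<d$. If $\psi$ is a Lie polynomial, then $P_\psi$ is alternal. Put
\[
P^\vee(v_1,\ldots,v_d)=P(v_d-v_{d-1},\ldots,v_2-v_1,v_1).
\]
Up to reversal this is \'Ecalle's swap \cite{Ecalle}. In depth $d\ge2$, the linearized double shuffle Lie algebra $\mathfrak{ls}$ consists of the $P$ such that $P$ and $P^\vee$ are both alternal.

The Broadhurst--Kreimer conjecture \cite{BK} predicts the number of multiple zeta values of each weight and depth. In Brown's formulation \cite{Brown_depth}, it describes the depth-graded Lie algebra over $\Q$ by generators in depths one and four and by quadratic relations attached to cusp forms. The conjecture is open.

\subsection{The Grothendieck--Teichm\"uller Lie algebra and the linearized pentagon}
The elements of Drinfeld's Lie algebra $\grt$ \cite{Drinfeld} satisfy the pentagon equation
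\begin{equation}\label{eq:pentagon}
\psi(t_{01},t_{12}+t_{13})+\psi(t_{02}+t_{12},t_{23})=\psi(t_{12},t_{23})+\psi(t_{01}+t_{02},t_{13}+t_{23})+\psi(t_{01},t_{12})
\end{equation}
in the infinitesimal braid Lie algebra $\mathfrak t_4$. The Lie bracket of $\grt$ is the Ihara bracket
\[
\{\psi,\varphi\}=[\psi,\varphi]+d_\psi\varphi-d_\varphi\psi,\qquad d_\psi(x)=0,\quad d_\psi(y)=[y,\psi].
\]
The Deligne--Drinfeld conjecture, which says that $\grt(\Q)$ is free on one generator in each odd weight $\ge3$, was recently proved by OpenAI \cite{OpenAI} by reduction modulo $2$; see also \cite{ES,Hirose,Willwacher}. In particular, Willwacher \cite{Willwacher} determined $\grt(\F_2)$ completely.

We consider the depth-graded problem. Let $D$ and $\partial$ be the derivations of $\K\langle x,a,b\rangle$ given by
\[
D:\ x\mapsto0,\quad a\mapsto[a,x],\quad b\mapsto0,\qquad\qquad \partial:\ x\mapsto0,\quad a\mapsto[a,b],\quad b\mapsto[b,a],
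\]
and let $x,a,b$ act by left multiplication. The lowest depth part of \eqref{eq:pentagon} is the \emph{linearized pentagon equation}
\begin{equation}\label{eq:linear}
\psi(x,a+b)-\psi(x,a)=\psi(x+D,\,b+\partial)\cdot 1,
\end{equation}
see Proposition \ref{prop:leading}. We write $\lgrt(\K)$ for the space of Lie polynomials of positive depth which satisfy \eqref{eq:linear}. It is graded by the weight $n$ and the depth $d$.

\subsection{The Kashiwara--Vergne Lie algebra and the two antipodes}
There are inclusions $\grt\hookrightarrow\mathfrak{dmr}_0\hookrightarrow\mathfrak{krv}_2$, where $\mathfrak{krv}_2$ is the Kashiwara--Vergne Lie algebra of \cite{AT}. The first is due to Furusho \cite{Furusho}; for the second see \cite{EF,Schneps}. They are expected to be equalities in weight $\ge3$, which has been verified up to weight $29$ \cite{NW}.

Ren \cite{Ren} showed that $\mathfrak{dmr}_0$ embeds in the symmetric part of $\mathfrak{krv}_2$, by comparing the antipodes of the shuffle and harmonic coproducts. In the depth-graded setting these antipodes reverse the variables of $P$ and of $P^\vee$. Our starting point is that $P$ and $P^\vee$ each have not only their own antipode, but also their own pentagon equation.

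\subsection{Main results}
In Section \ref{sec:preliminary} we rewrite \eqref{eq:linear} in depth $d$ as a system of $2^d-1$ identities, each involving finitely many unimodular substitutions in $P_\psi$. We call \emph{harmonic pentagon equation} the system obtained by applying the contragredient substitutions to $P^\vee$ (Definition \ref{def:harmonic}). In depth two the nontrivial identities of the two systems are
\begin{align*}
P(u_1,u_2)&=-P(-u_1,u_1+u_2)=P(-u_2,u_1+u_2),\\
P^\vee(v_1,v_2)&=-P^\vee(v_2-v_1,v_2)=P^\vee(v_1-v_2,v_1).
\end{align*}
Our first result holds over any field.

\begin{Th}\label{th:duality}
For every $P\in\K[u_1,\ldots,u_d]$, the following two conditions are equivalent.
\begin{enumerate}
\item $P$ is alternal and satisfies the linearized pentagon equation.
\item $P^\vee$ is alternal and satisfies the harmonic pentagon equation.
\end{enumerate}
\end{Th}

Thus the depth-graded form of Furusho's inclusion is part of a symmetry of the pentagon equation itself.

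The second result is the main one. Let $\St_d$ denote the Steinberg module of $\GL_d(\F_2)$ with coefficients in $\F_2$.

\begin{Th}\label{th:lambda}
The space $\lgrt(\F_2)$ is a Lie algebra under the Ihara bracket, with the following structure.
\begin{enumerate}
\item It is generated by $e_0,e_1,e_2,\ldots$, and a complete set of defining relations is
\begin{equation}\label{eq:relations}
\sum_{l=0}^{i}\binom il\{e_{i+l+m},e_{2i-l}\}=0\qquad(i\ge0,\ m\ge1).
\end{equation}
\item The monomials $e_{i_1}\cdots e_{i_d}$ with $i_{j+1}\le 2i_j$ for all $j$ form a basis of its enveloping algebra.
\item Its $d$-th homology is concentrated in depth $d$, and
\[
H_d(\lgrt(\F_2))\cong\Hom_{\GL_d(\F_2)}\big(\St_d,\F_2[u_1,\ldots,u_d]\big).
\]
\item The dimensions $l_{n,d}=\dim\lgrt(\F_2)_{n,d}$ are determined by
\begin{equation}\label{eq:hilbert}
\prod_{n,d}(1-s^nt^d)^{l_{n,d}}=\sum_{d\ge0}\frac{(-t)^d\,s^{2^d-1}}{(1-s)(1-s^3)\cdots(1-s^{2^d-1})}.
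\end{equation}
\end{enumerate}
\end{Th}

The condition in (2) is the admissibility condition of the Lambda algebra \cite{six}, the $E_1$-term of the Adams spectral sequence. The relation \eqref{eq:relations} for $(i,m)=(2,4)$ is the reduction of the weight $12$ relation $\{e_2,e_8\}=3\{e_4,e_6\}$ of Ihara and Takao. In contrast with the conjectural picture over $\Q$, there are no generators of higher depth.

We give two consequences. The first is in characteristic zero.

\begin{Cor}\label{cor:bound}
We have $\dim\lgrt(\Q)_{n,d}\le l_{n,d}$ for all $n,d$. The space of depth-graded motivic multiple zeta values modulo $\zeta(2)$, of weight $n$ and depth $d$, has dimension at most the number of sequences $(k_1,\ldots,k_d)$ with
\[
k_1+\cdots+k_d=n,\qquad k_j\ge2,\qquad k_{j+1}<2k_j .
\]
\end{Cor}

\begin{Cor}\label{cor:pascal}
The depth-graded Lie algebra associated with $\F_2\cdot[x,y]\oplus\grt(\F_2)$ is the subalgebra of $\lgrt(\F_2)$ generated by $e_1$ and $e_2$, and it is free. Its enveloping algebra has dimension $\binom{d}{n-2d}$ in weight $n$ and depth $d$.
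\end{Cor}

Machide \cite{Machide} observed the same binomial pattern experimentally for the double shuffle relations modulo $2$.

\begin{Rem}
We do not prove that $\mathfrak{ls}$ and $\lgrt$ agree in depth $\ge2$, or that the inclusions $\grt\hookrightarrow\mathfrak{dmr}_0\hookrightarrow\mathfrak{krv}_2$ are equalities. We do not prove the Broadhurst--Kreimer conjecture over $\Q$ either, and the bounds of Corollary \ref{cor:bound} are not sharp in general.
\end{Rem}

\begin{Rem}
We indicate the earlier work on which we draw. The connection between the depth filtration and $\GL_d(\Z)$ is due to Goncharov \cite{Goncharov}, and the element $\sym(r)$ below is his symbol of an iterated integral. Charlton, Radchenko and Rudenko \cite{CRR} interpreted such symbols in the tensor square of the Steinberg module. Lemmas \ref{lem:reduction} and \ref{lem:dual} are versions of their basis and duality statements, which we prove directly because we need them over $\Z$ and $\F_2$. The idea of bounding the solutions of the pentagon equation by reduction modulo $2$ comes from \cite{OpenAI,Willwacher}, although our argument is different. The proof of Theorem \ref{th:lambda} uses two external results on Steinberg modules, from \cite{MNP} and \cite{MP,KM}. They are stated in Section \ref{sec:steinberg}.
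\end{Rem}

{\bf Organization of the paper.} In Section \ref{sec:preliminary} we introduce symbols and write the linearized pentagon equation in terms of them. Theorem \ref{th:duality} is proved in Section \ref{sec:duality} and Theorem \ref{th:lambda} in Section \ref{sec:lambda}. The two corollaries are proved in Section \ref{sec:consequences}.

\section{Preliminary}\label{sec:preliminary}

\subsection{Frames and symbols}
In this subsection and the next one, $V$ is a vector space of dimension $d$ over $\Q$ or over $\F_2$. Linear combinations have coefficients in $\Z$ in the first case and in $\F_2$ in the second.

A \emph{frame} is an ordered $d$-tuple of lines $L=(L_1,\ldots,L_d)$ with $V=L_1\oplus\cdots\oplus L_d$. We regard it as a word. Let $\W(V)$ be the free module on the frames, and let $\Sh\subset\W(V)$ be spanned by the shuffle products of $(L_1,\ldots,L_p)$ with $(L_{p+1},\ldots,L_d)$, for $0<p<d$.

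For a nonzero linear form $X$ on $V$, call a line \emph{transversal} if it is not contained in $\ker X$. If all the lines of a frame $L$ are transversal, let $N_X(L)$ be the basis $(T_1,\ldots,T_d)$ with $T_i\in L_i$ and $X(T_i)=1$. Otherwise put $N_X(L)=0$. We extend $N_X$ linearly. It sends shuffle products to shuffle products or to zero.

Let $r=(r_1,\ldots,r_d)$ be a linearly independent sequence and put $r_0=0$. We call the $r_p$ the \emph{vertices} and the $r_p-r_{p-1}$ the \emph{edges} of $r$. Write $r\setminus q$ for the sequence with $r_q$ deleted. The \emph{symbol} of $r$ is defined by $\sym(\emptyset)=1$ and
\begin{equation}\label{eq:symbol}
\sym(r)=\langle r_1\rangle\,\sym(r\setminus1)+\sum_{p=1}^{d-1}\langle r_{p+1}-r_p\rangle\,\big(\sym(r\setminus(p+1))-\sym(r\setminus p)\big),
\end{equation}
where $\langle v\rangle$ is the line spanned by $v$ and the product is concatenation. A term of $\sym(r)$ is thus obtained in $d$ steps. At each step one records the line of an edge and deletes an endpoint of this edge other than $r_0$.

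For a basis $r$ of $V$ we have $\sym(r)\in\W(V)$. Moreover, the recorded edges in any term form a basis of the lattice spanned by $r$. If $X(r_i)=1$ for all $i$, only the first term of \eqref{eq:symbol} is transversal at each step, so that
\begin{equation}\label{eq:normal}
N_X\sym(r)=r .
\end{equation}

\subsection{Integrable elements}
Attach a letter $t_L$ to each line $L$ of $V$. An element of $\W(V)$ is a linear form on the words of length $d$ in these letters, which vanishes on the words that are not frames. We call it \emph{integrable} if it vanishes on all the expressions
\begin{equation}\label{eq:holonomy}
w\,\Big[t_L,\sum_{L'\subset\Pi}t_{L'}\Big]\,w',
\end{equation}
where $\Pi$ is a plane, $L\subset\Pi$, and $w,w'$ are words. Only finitely many terms of the sum contribute.

\begin{Lemma}\label{lem:integrable}
For every basis $r$ of $V$, the symbol $\sym(r)$ is integrable.
\end{Lemma}

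\begin{proof}
Consider the standard representation of the infinitesimal braid Lie algebra with strands $0,\ldots,d$ on the free algebra on $z_1,\ldots,z_d$. The generator $t_{0j}$ acts by left multiplication by $z_j$. For $i,j\ge1$, the generator $t_{ij}$ acts by the derivation which sends $z_i$ to $[z_i,z_j]$, sends $z_j$ to $[z_j,z_i]$, and kills the other letters.

Let $t_L$ act as $t_{ij}$ if $L=\langle r_i-r_j\rangle$, and by zero otherwise. If a plane contains more than one line of this form, then these lines come from a triangle or from two disjoint pairs. The braid relations therefore show that the commutators in \eqref{eq:holonomy} act by zero. On the other hand, the coefficient of $z_1\cdots z_d$ in $t_{L_1}\cdots t_{L_d}\cdot1$ satisfies the recursion \eqref{eq:symbol}. Hence it is the coefficient of $(L_1,\ldots,L_d)$ in $\sym(r)$.
\end{proof}

\begin{Lemma}\label{lem:reduction}
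Let $z\in\W(V)$ be integrable, let $X\neq0$, and write $N_Xz=\sum_Tc_TT$.
\begin{enumerate}
\item If $N_Xz$ is a combination of shuffle products, then $z\in\Sh$.
\item In general, $z\equiv\sum_Tc_T\,\sym(T)$ modulo $\Sh$.
\end{enumerate}
\end{Lemma}

\begin{proof}
An element of $\W(V)$ lies in $\Sh$ if and only if it vanishes on all the Lie monomials in the lines of a frame. This holds over any coefficient ring: modulo shuffles, a multilinear word is a combination of words with a prescribed first letter, and these words are dual to the left-normed brackets beginning with that letter.

Fix such a Lie monomial, and a finite set of lines containing its lines and those occurring in $z$. Let $\mathfrak h$ be the Lie ring generated by the corresponding $t_L$, with the commutators in \eqref{eq:holonomy} as relations. Then $z$ is a linear form on the degree $d$ part of $U(\mathfrak h)$. Let $\mathfrak n\subset\mathfrak h$ be the subring generated by the transversal lines.

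Suppose that $L\subset\ker X$ and that $L'$ is transversal. Then $L$ is the only non-transversal line of the plane $L+L'$, so the relation attached to $L'$ and this plane gives $[t_{L'},t_L]\in\mathfrak n$. Hence $\mathfrak n$ is an ideal. A frame contains at least one transversal line, so our Lie monomial lies in $\mathfrak n$. Under the hypothesis of (1), $z$ vanishes on the Lie polynomials in transversal lines. This proves (1).

The element $z-\sum c_T\sym(T)$ is integrable by Lemma \ref{lem:integrable}, and $N_X$ kills it by \eqref{eq:normal}. So (2) follows from (1).
\end{proof}

\subsection{The linearized pentagon equation in terms of symbols}
We first justify the name of equation \eqref{eq:linear}.

\begin{Prop}\label{prop:leading}
Let $\psi\ne0$ be a Lie polynomial of weight $n\ge2$ which satisfies \eqref{eq:pentagon}. Then its lowest depth part $\psi_d$ belongs to $\lgrt(\K)$.
\end{Prop}

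\begin{proof}
In the standard representation of $\mathfrak t_4$ on $\K\langle x,a,b\rangle$, the generators $t_{01},t_{12},t_{13}$ act by left multiplication by $x,a,b$. The generator $t_{23}$ acts by $\partial$. The generator $t_{02}$ acts by $D+D'$, where $D'$ is the derivation $x\mapsto[x,a]$, $a\mapsto0$, $b\mapsto0$.

Apply \eqref{eq:pentagon} to $1$ and take the part of degree $d$ in $a,b$. The term $\psi(t_{12},t_{23})$ has degree $n>d$. The term $\psi(t_{02}+t_{12},t_{23})$ contributes $\psi_d(D,\partial)\cdot1=0$. The other three terms give \eqref{eq:linear} for $\psi_d$.
\end{proof}

Let $\Lambda$ be a free abelian group of rank $d$. By a \emph{mould} on $\Lambda$ we mean a function $f$ from the ordered bases of $\Lambda$ to an abelian group, extended linearly. It is \emph{alternal} if it kills the shuffle products. A \emph{colouring} of a basis $r$ is a nonzero linear form $X$ with $X(r_i)\in\{0,1\}$ for all $i$. For a colouring, $X$ takes the values $0,\pm1$ on all the differences $r_i-r_j$. Hence $N_X\sym(r)$ is a combination of bases of $\Lambda$.

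\begin{Def}
A mould $f$ satisfies the \emph{pentagon relations} if
\begin{equation}\label{eq:cut}
f(r)=f\big(N_X\sym(r)\big)
\end{equation}
for every basis $r$ of $\Lambda$ and every colouring $X$ of $r$.
\end{Def}

Let $r^*$ denote the basis dual to $r$. To $\psi\in C_d$ we attach the mould
\[
f_\psi(r)=P_\psi(r^*)\in\Sym(\Lambda^*\otimes\K).
\]
It is equivariant under $\GL(\Lambda)$, so an identity such as \eqref{eq:cut} needs to be checked for only one basis $r$.

Put $a_k=\ad_x^k(a)$ and $b_k=\ad_x^k(b)$. An element of degree $d$ in these letters has one component for each word $\varepsilon\in\{0,1\}^d$, where $0$ stands for a letter $a_k$ and $1$ for a letter $b_k$. As before, we record each component by a polynomial in $u_1,\ldots,u_d$. Let $r$ be the basis with $r^*=(u_1,\ldots,u_d)$.

\begin{Prop}\label{prop:coordinates}
Let $\psi\in C_d$ and let $X(r_i)=\varepsilon_i$. The $\varepsilon$-component of $\psi(x+D,b+\partial)\cdot1$ is $f_\psi(N_X\sym(r))$ if $\varepsilon\neq0$, and it vanishes if $\varepsilon=0$. Consequently $\psi$ satisfies \eqref{eq:linear} if and only if $f_\psi$ satisfies the pentagon relations.
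\end{Prop}

\begin{proof}
Put $\Theta_k=\ad_{x+D}^k(b+\partial)$. Induction on $k$ gives $\Theta_k=b_k+\partial_k$, where $\partial_k$ is the derivation which kills $x$ and satisfies
\begin{equation}\label{eq:partial}
\partial_k(a_j)=\ad_x^j[a,b_k],\qquad \partial_k(b_j)=(-1)^k\ad_x^j[b,a_k].
\end{equation}
We may assume that $\psi=e_{k_1}\cdots e_{k_d}$. Then $\psi(x+D,b+\partial)\cdot1=\Theta_{k_1}w$ with $w=\Theta_{k_2}\cdots\Theta_{k_d}\cdot1$.

Put $\varepsilon_0=0$, and let $\eta_q=1$ if $\varepsilon_q=1$ and $\eta_q=-1$ otherwise. By \eqref{eq:partial}, the $\varepsilon$-component of $\Theta_{k_1}w$ is a sum over the pairs $\{q,q'\}=\{p,p+1\}$ with $0\le p<d$, $\varepsilon_p\ne\varepsilon_{p+1}$ and $q\neq0$. The corresponding term is
\[
\pm(\eta_qu_q)^{k_1}\,w_{\varepsilon\setminus q}(u').
\]
The sign is $+$ for $q=p+1$ and $-$ for $q=p$. The sequence $u'$ is obtained by deleting $u_q$ and, if $q'\neq0$, adding it to $u_{q'}$.

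The vector $T_1=\eta_q(r_q-r_{q'})$ satisfies $X(T_1)=1$, and $(\eta_qu_q,u')$ is the basis dual to $(T_1,r\setminus q)$. We have therefore obtained the recursion \eqref{eq:symbol}, restricted to transversal lines. The first assertion follows by induction on $d$.

Finally, the $\varepsilon$-component of $\psi(x,a+b)-\psi(x,a)$ is $P_\psi=f_\psi(r)$ for $\varepsilon\ne0$, and it is zero for $\varepsilon=0$.
\end{proof}

\begin{Def}\label{def:harmonic}
The polynomial $P^\vee$ satisfies the \emph{harmonic pentagon equation} if the mould $(v_1,\ldots,v_d)\mapsto P^\vee(v_1,\ldots,v_d)$ on $\Lambda^*$ satisfies the pentagon relations.
\end{Def}

\section{Proof of Theorem \ref{th:duality}}\label{sec:duality}

Let $V=\Lambda\otimes\Q$. For a basis $r$ of $\Lambda$ with dual basis $(m_1,\ldots,m_d)$, put
\[
n_p=m_p+\cdots+m_d,\qquad r^\vee=(n_d,\ldots,n_1).
\]
The $n_p$ form the basis dual to the edges of $r$, and the edges of $r^\vee$ are $m_d,\ldots,m_1$. Hence $r^{\vee\vee}=r$. For a mould $f$ on $\Lambda$, define a mould on $\Lambda^*$ by $f^\vee(r^\vee)=f(r)$. If $f(r)=P(r^*)$, then $f^\vee(v)=P^\vee(v)$. By Proposition \ref{prop:coordinates}, Theorem \ref{th:duality} is a special case of the following statement.

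\begin{Th}\label{th:moulds}
A mould $f$ is alternal and satisfies the pentagon relations if and only if the same holds for $f^\vee$.
\end{Th}

\subsection{Two properties of the symbol}
For a frame $L$ of $V$, let $L^\vee$ be the frame of $V^*$ whose $i$-th line annihilates all $L_j$ with $j\neq i$. The resulting map $\W(V)\to\W(V^*)$ preserves $\Sh$.

\begin{Lemma}\label{lem:dual}
We have $\sym(r)^\vee=\sym(r^\vee)$.
\end{Lemma}

\begin{proof}
Let $g_p=r_p-r_{p-1}$, and write down the sequence of labels
\[
g_1,\ r_1,\ g_2,\ r_2,\ \ldots,\ g_d,\ r_d .
\]
A step of \eqref{eq:symbol} chooses an edge and an endpoint, that is, two adjacent labels. Its sign is $+$ exactly when the edge precedes the vertex. If the deleted vertex lies on a second edge, the two edges merge, and we give the merged edge the label of the second one. The step then simply removes the two chosen labels.

Consider a term $L$ of $\sym(r)$, and let $g_{\pi(i)}$ and $r_{\tau(i)}$ be the labels removed at step $i$. At every stage an edge equals its label plus a sum of removed edge labels, and it is a difference of surviving vertices. Therefore
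\begin{equation}\label{eq:flags}
L_i\subset\langle g_{\pi(1)},\ldots,g_{\pi(i)}\rangle\cap\langle r_{\tau(i)},\ldots,r_{\tau(d)}\rangle .
\end{equation}

The sequence of labels of $r^\vee$ is $m_d,n_d,\ldots,m_1,n_1$. It is obtained by reversing the sequence above and replacing $r_p,g_p$ by $m_p,n_p$. Edges and vertices are exchanged and so is their order. This gives a sign-preserving bijection between the terms of $\sym(r)$ and those of $\sym(r^\vee)$. By \eqref{eq:flags} applied to $r^\vee$, the term $L'$ which corresponds to $L$ satisfies
\[
L'_i\subset\langle m_{\tau(1)},\ldots,m_{\tau(i)}\rangle\cap\langle n_{\pi(i)},\ldots,n_{\pi(d)}\rangle .
\]
The first span annihilates $L_j$ for $j>i$, and the second annihilates $L_j$ for $j<i$. Hence $L'=L^\vee$.
\end{proof}

We regard a vector of $\Lambda$ as a linear form on $\Lambda^*$. Every vertex $r_q$ is then a colouring of $r^\vee$, since $n_p(r_q)$ is $1$ for $p\le q$ and $0$ otherwise. The last vertex has a stronger property.

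\begin{Lemma}\label{lem:last}
Let $X$ be a colouring of $r$, and let $T$ be a basis occurring in $N_X\sym(r)$. Then $r_d$ is a colouring of $T^\vee$.
\end{Lemma}

\begin{proof}
Let $\rho_p$ be the last surviving vertex before step $p$, so that $\rho_1=r_d$ and $\rho_{d+1}=0$. If $\rho_p$ is not deleted at step $p$, then $\rho_{p+1}=\rho_p$. If it is deleted, then the recorded edge is $\rho_p-\rho_{p+1}$. In both cases
\[
\rho_p-\rho_{p+1}=\big(X(\rho_p)-X(\rho_{p+1})\big)\,T_p .
\]
Summing over $p$ gives the coordinates of $r_d$ in the basis $T$. The sum of the coordinates with indices $p,\ldots,d$ telescopes to $X(\rho_p)$, which is $0$ or $1$. These sums are the values of $r_d$ on the vectors of $T^\vee$.
\end{proof}

\subsection{Proof of Theorem \ref{th:moulds}}
Since $f^{\vee\vee}=f$, one implication is enough. Suppose that $f^\vee$ is alternal and satisfies the pentagon relations. Extend $f^\vee$ by zero to the bases of $V^*$ which are not bases of $\Lambda^*$. The extension is still alternal. For $0\neq\rho\in\Lambda$, define a linear map on $\W(V)$ by
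\[
Z_\rho(z)=f^\vee\big(N_\rho(z^\vee)\big).
\]
It vanishes on $\Sh$. By Lemma \ref{lem:dual} and the pentagon relations for $f^\vee$,
\begin{equation}\label{eq:Z}
Z_\rho(\sym(r))=f^\vee(r^\vee)=f(r)\qquad\text{whenever $\rho$ is a colouring of $r^\vee$.}
\end{equation}

Let $X$ be a colouring of $r$ and write $N_X\sym(r)=\sum c_TT$. By Lemma \ref{lem:reduction}(2), we have $\sym(r)\equiv\sum c_T\sym(T)$ modulo $\Sh$. We apply $Z_\rho$ with $\rho=r_d$. By Lemma \ref{lem:last}, formula \eqref{eq:Z} applies to every term, and we obtain $f(r)=\sum c_Tf(T)$. These are the pentagon relations for $f$.

It remains to prove that $f$ is alternal. Let $w$ run over the shuffles of $(r_1,\ldots,r_p)$ with $(r_{p+1},\ldots,r_d)$, and let $X(r_i)=1$ for all $i$. By \eqref{eq:normal} we have $N_X\sum_w\sym(w)=\sum_ww$. Lemma \ref{lem:reduction}(1) then gives $\sum_w\sym(w)\in\Sh$. The vector $r_1$ is a vertex of every $w$, hence a colouring of every $w^\vee$. Applying $Z_{r_1}$ gives $\sum_wf(w)=0$. \qed

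\section{Proof of Theorem \ref{th:lambda}}\label{sec:lambda}

In this section $\K=\F_2$, $V=\F_2^d$ and $G=\GL(V)$. Frames are now the same as bases, and $G$ permutes them simply transitively. The mould $f_\psi$ depends only on the reduction of a basis modulo $2$, and $\psi\mapsto f_\psi$ is an isomorphism
\[
C_d\cong\Hom_G\big(\W(V),\Sym V^*\big).
\]
Every nonzero linear form on $V$ is a colouring of every basis. So, by Proposition \ref{prop:coordinates}, equation \eqref{eq:linear} says that \eqref{eq:cut} holds for all bases $r$ of $V$ and all $X\neq0$.

\subsection{A projector onto the solutions}
Let $\mathfrak f\subset C$ be the free Lie algebra on the $e_k$. Let
\[
\beta:(\mathfrak f,[\,,])\to(\mathfrak f,\{\,,\})
\]
be the Lie algebra morphism with $\beta(e_k)=e_k$ for all $k$. Its image is the Lie subalgebra generated by the $e_k$ under the Ihara bracket.

\begin{Prop}\label{prop:projector}
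For $\psi\in\mathfrak f$ of depth $d$ we have
\begin{equation}\label{eq:beta}
f_{\beta(\psi)}(r)=f_\psi(\sym(r)).
\end{equation}
The map $\beta$ is a linear projector of $\mathfrak f$ onto $\lgrt(\F_2)$.
\end{Prop}

\begin{proof}
For $\varphi\in\mathfrak f$, let $\lambda_\varphi$ be the operator $w\mapsto\varphi w+d_\varphi(w)$ on $C$. We have $[\lambda_\varphi,\lambda_{\varphi'}]=\lambda_{\{\varphi,\varphi'\}}$ and $\lambda_\varphi\cdot1=\varphi$. Hence $\beta(\psi)$ is obtained by substituting $\lambda_{e_k}$ for $e_k$ in $\psi$ and applying the result to $1$.

Now set $a=b=y$. The sign in \eqref{eq:partial} is trivial in characteristic $2$, so this substitution intertwines $\Theta_k$ with $\lambda_{e_k}$. It therefore sends the right-hand side of \eqref{eq:linear} to $\beta(\psi)$. On polynomials, the substitution adds up the components. By Proposition \ref{prop:coordinates},
\[
f_{\beta(\psi)}(r)=\sum_{X\neq0}f_\psi\big(N_X\sym(r)\big).
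\]
For every basis of $V$ there is exactly one linear form which equals $1$ on all its vectors. Hence $\sum_XN_X$ is the identity, and \eqref{eq:beta} follows.

If $\psi\in\lgrt(\F_2)$, each of the $2^d-1$ terms of the last sum equals $f_\psi(r)$. Since $2^d-1$ is odd, $\beta(\psi)=\psi$.

Conversely, let $\psi\in\mathfrak f$ be arbitrary and write $N_X\sym(r)=\sum c_TT$. The mould $f_\psi$ vanishes on $\Sh$. By Lemma \ref{lem:reduction}(2) and \eqref{eq:beta},
\[
f_{\beta(\psi)}(r)=f_\psi(\sym(r))=\sum_Tc_Tf_\psi(\sym(T))=\sum_Tc_Tf_{\beta(\psi)}(T).
\]
So $\beta(\psi)\in\lgrt(\F_2)$.
\end{proof}

In particular, $\lgrt(\F_2)$ is a Lie algebra and is generated by the $e_k$. It remains to determine $\ker\beta$.

\subsection{Steinberg modules}\label{sec:steinberg}
For a nonzero $\F_2$-vector space $E$, let $\St(E)$ be its Steinberg module with coefficients in $\F_2$. It is a projective $\F_2[\GL(E)]$-module, generated by the apartment classes of the bases of $E$. For a line it is $\F_2$. For a plane with nonzero vectors $p,q,r$, the relations among the apartment classes are
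\begin{equation}\label{eq:plane}
[p,q]=[q,p],\qquad [p,q]+[q,r]+[r,p]=0 .
\end{equation}
Concatenation of bases defines a product $\St(E)\otimes\St(E')\to\St(E\oplus E')$. The bar complex of this product has terms
\[
B_j(V)=\bigoplus_{V=V_1\oplus\cdots\oplus V_j}\St(V_1)\otimes\cdots\otimes\St(V_j),\qquad 1\le j\le d,
\]
where the $V_i$ are nonzero. Its differential is the sum of the products of adjacent factors. Note that $B_d(V)=\W(V)$. Put
\[
\mathcal S_d=\Hom_{\GL_d(\F_2)}\big(\St_d,\F_2[u_1,\ldots,u_d]\big),\qquad\mathcal S_0=\F_2,
\]
where a polynomial of degree $w$ has weight $w+d$. We use the following two results.

\begin{Th}[Miller--Nagpal--Patzt \cite{MNP}]\label{th:MNP}
The Steinberg monoid of a field is Koszul. In particular, $B_\bullet(V)$ has no homology in degrees $j<d$.
\end{Th}

\begin{Th}[Mitchell--Priddy \cite{MP}, Kuhn--Mitchell \cite{KM}]\label{th:KM}
The Hilbert series of $\mathcal S_d$ with respect to the weight is
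\[
S_d(s)=\frac{s^{2^d-1}}{(1-s)(1-s^3)\cdots(1-s^{2^d-1})}.
\]
\end{Th}

By \eqref{eq:plane}, the space $\mathcal S_2$ is the subspace $R\subset C_2$ of the polynomials which satisfy
\begin{equation}\label{eq:R}
P(u_1,u_2)=P(u_2,u_1),\qquad P(u_1,u_2)+P(u_2,u_1+u_2)+P(u_1+u_2,u_1)=0 .
\end{equation}

\begin{Lemma}\label{lem:R}
The space $R$ has the basis
\[
R_{i,m}=\big(u_1u_2(u_1+u_2)\big)^i\,(u_1^m+u_2^m),\qquad i\ge0,\ m\ge1 .
\]
We have $R\subset\mathfrak f$ and $\beta(R)=0$.
\end{Lemma}

\begin{proof}
The polynomial $u_1u_2(u_1+u_2)$ is invariant under $\GL_2(\F_2)$, and $u_1^m+u_2^m$ satisfies \eqref{eq:R}. So $R_{i,m}\in R$. The monomial of $R_{i,m}$ with the smallest exponent of $u_1$ is $u_1^iu_2^{2i+m}$, so the $R_{i,m}$ are linearly independent. Their generating series by weight is $s^3/((1-s)(1-s^3))=S_2(s)$. Hence they form a basis.

The polynomial $R_{i,m}$ records the element $\sum_l\binom il[e_{i+l+m},e_{2i-l}]$ of $\mathfrak f$. In depth two, \eqref{eq:beta} reads
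\[
P_{\beta(\psi)}=P_\psi(u_1,u_2)+P_\psi(u_2,u_1+u_2)+P_\psi(u_1,u_1+u_2),
\]
and this vanishes on $R$ by \eqref{eq:R}.
\end{proof}

Let $(R)$ be the two-sided ideal of $C$ generated by $R$. Let $Z(V)$ be the kernel of the differential $B_d(V)\to B_{d-1}(V)$.

\begin{Prop}\label{prop:koszul}
\begin{enumerate}
\item If $\psi\in C_d$ and $f_\psi$ vanishes on $Z(V)$, then $\psi\in(R)$.
\item The algebra $C/(R)$ has Hilbert series $\big(\sum_{d\ge0}(-t)^dS_d(s)\big)^{-1}$, and $\operatorname{Tor}^{C/(R)}_d(\F_2,\F_2)\cong\mathcal S_d$.
\end{enumerate}
\end{Prop}

\begin{proof}
The module $B_j(V)$ is a direct sum of modules induced from the projective modules $\St_{d_1}\otimes\cdots\otimes\St_{d_j}$ over the subgroups $\GL_{d_1}(\F_2)\times\cdots\times\GL_{d_j}(\F_2)$. So it is projective. By Theorem \ref{th:MNP}, the sequence
\[
0\to Z(V)\to B_d(V)\to\cdots\to B_1(V)\to0
\]
is exact, and by projectivity it splits. It therefore stays exact after we apply $\Hom_G(-,\Sym V^*)$.

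Frobenius reciprocity gives
\[
\Hom_G\big(B_j(V),\Sym V^*\big)=\bigoplus_{d_1+\cdots+d_j=d}\mathcal S_{d_1}\otimes\cdots\otimes\mathcal S_{d_j},\qquad d_i\geq 1.
\]
For $j=d$ this is $C_d$. The image in $C_d$ of the term $j=d-1$ is $\sum_iC_{i-1}RC_{d-i-1}$, the depth $d$ part of $(R)$. Exactness at $C_d$ gives (1).

The dual of the Steinberg product makes $\mathcal S=\bigoplus\mathcal S_d$ a connected coalgebra, and the complexes above form its cobar construction. We have shown that this cobar construction is a resolution of the algebra $C/(R)$. Its Euler characteristic gives the Hilbert series. It is free as a graded algebra, on the generators $\mathcal S_d$ with $d\ge1$, and its differential is quadratic. So it also computes $\operatorname{Tor}$, as stated in (2).
\end{proof}

\subsection{End of the proof}
Let $\mathfrak q$ be the quotient of $\mathfrak f$ by the Lie ideal generated by $R$. Then $U(\mathfrak q)=C/(R)$. By Proposition \ref{prop:projector} and Lemma \ref{lem:R}, the map $\beta$ induces a surjection $\mathfrak q\to\lgrt(\F_2)$. We show that it is injective.

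First, every element of $Z(V)$ is integrable. Indeed, let $p,q,r$ be the nonzero vectors of a plane. Pairing with $[t_p,t_q+t_r]$ takes the value $1$ on the bases containing $p$ and the value $0$ on the other two. This respects the relations \eqref{eq:plane}. Hence the pairing with an expression \eqref{eq:holonomy} factors through one component of the differential $B_d(V)\to B_{d-1}(V)$.

Now let $\psi\in\mathfrak f$ have depth $d$ and suppose that $\beta(\psi)=0$. By \eqref{eq:beta}, the mould $f_\psi$ vanishes on all symbols, and it vanishes on $\Sh$ because it is alternal. By Lemma \ref{lem:reduction}(2), it vanishes on all integrable elements, and in particular on $Z(V)$. Proposition \ref{prop:koszul}(1) gives $\psi\in(R)$. So $\psi$ maps to zero in $U(\mathfrak q)$, and hence in $\mathfrak q$ by the Poincar\'e--Birkhoff--Witt theorem.

Thus $\lgrt(\F_2)\cong\mathfrak q$. Together with Lemma \ref{lem:R}, this proves part (1) of Theorem \ref{th:lambda}. Parts (3) and (4) follow from Proposition \ref{prop:koszul}(2), Theorem \ref{th:KM} and the Poincar\'e--Birkhoff--Witt theorem.

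For part (2), call a monomial \emph{admissible} if $i_{j+1}\le2i_j$ for all $j$. If $k>2i$, the relation $R_{i,k-2i}$ expresses $e_ie_k$ as a sum of products $e_{i'}e_{k'}$ with $i'>i$. Such a rewriting preserves weight and depth, and increases a monomial lexicographically. Hence the admissible monomials span $C/(R)$.

To count them, observe that the sequences of length $d$ with $i_{j+1}>2i_j$ for \emph{every} $j$ have generating series $S_d(s)$ by weight. Indeed, the numbers $i_1$ and $i_{j+1}-2i_j-1$ are arbitrary nonnegative integers, and they contribute to the weight with the multiplicities $2^d-1,2^{d-1}-1,\ldots,1$. By inclusion and exclusion, the admissible monomials have generating series $\big(\sum_d(-t)^dS_d(s)\big)^{-1}$. This is the Hilbert series of $C/(R)$, so they form a basis. \qed

\section{Multiple zeta values and the Grothendieck--Teichm\"uller Lie algebra}\label{sec:consequences}

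\subsection{Proof of Corollary \ref{cor:bound}}
In each weight and depth, \eqref{eq:linear} is a linear system with integer coefficients on the free Lie ring. Its rank over $\F_2$ is at most its rank over $\Q$. Hence $\dim\lgrt(\Q)_{n,d}\le l_{n,d}$.

The motivic Lie algebra $\mathfrak g^{\mathfrak m}$ embeds in $\grt(\Q)$ \cite{Brown_MT}, and the depth-graded motivic multiple zeta values modulo $\zeta(2)$ form the graded dual of $U(\gr\mathfrak g^{\mathfrak m})$ \cite{Brown_depth}. By Proposition \ref{prop:leading}, $\gr\mathfrak g^{\mathfrak m}$ is contained in the part of $\lgrt(\Q)$ of weight at least $3$. So the Hilbert series of $U(\gr\mathfrak g^{\mathfrak m})$ is bounded coefficientwise by
\[
(1-st)\prod_{n,d}(1-s^nt^d)^{-l_{n,d}},
\]
where we have removed the factor of $e_0$.

By Theorem \ref{th:lambda}(2), the product counts the admissible monomials. In an admissible monomial, the letters $e_0$ can only form a final block. Multiplication by $1-st$ therefore leaves the admissible monomials without $e_0$. Setting $k_j=i_j+1$ gives the stated conditions. \qed

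\begin{Rem}
In depth two, Lemma \ref{lem:R} gives $l_{w+2,2}=\lceil w/2\rceil-\lceil w/3\rceil$. For even $w$ this equals $\lfloor w/6\rfloor$, which is the dimension of $\mathfrak{ls}$ over $\Q$ in that weight and depth. The count above also shows that $\lgrt(\Q)_{n,d}=0$ for $n<2d$, apart from the line spanned by $y$.
\end{Rem}

\subsection{Proof of Corollary \ref{cor:pascal}}
Willwacher \cite{Willwacher} proved that $\F_2\cdot[x,y]\oplus\grt(\F_2)$ is a Lie algebra under the Ihara bracket, freely generated by $[x,y]$ and $[x+y,[x,y]]$. The lowest depth parts of these two generators are $e_1$ and $e_2$.

Every monomial in $e_1$ and $e_2$ is admissible. By Theorem \ref{th:lambda}(2), these two elements generate a free subalgebra of $U(\lgrt(\F_2))$, and hence a free Lie subalgebra of $\lgrt(\F_2)$. The Ihara bracket respects the depth. So the lowest depth part of a nonzero Lie polynomial in the two generators is its part with the fewest letters, evaluated at $e_1,e_2$, and this is nonzero. The associated graded Lie algebra is therefore the free Lie algebra on $e_1$ and $e_2$.

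A monomial of weight $n$ and depth $d$ in $e_1,e_2$ contains $n-2d$ letters $e_2$. There are $\binom d{n-2d}$ such monomials. \qed

\end{document}
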